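\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{obs}[lemma]{Remark}
\newcommand{\ku}{\Bbbk}
\newcommand{\Sn}{\mathbb S}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\BV}{\mathfrak B}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\bG}{\mathbf G}
\newcommand{\ot}{\otimes}
\newcommand{\D}{\Delta}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\gr}{gr}
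\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\br}{br}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title[Hopf algebras with coradical $\ku^{\Sn_n}$]{Finite-dimensional Hopf algebras over the dual group algebras of all symmetric groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We complete the classification of the finite-dimensional Hopf algebras whose coradical is the algebra of functions on a symmetric group. Over $\Sn_5$ we obtain two infinite families of dimension $995\,328\,000$. Along the way we determine all finite-dimensional Nichols algebras over $\Sn_5$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\ku$ be an algebraically closed field of characteristic $0$. We study finite-dimensional Hopf algebras $A$ whose coradical is a Hopf subalgebra isomorphic to $\ku^{\Sn_n}$, the algebra of functions on $\Sn_n$. For such an $A$ one has $\gr A\simeq R\#\ku^{\Sn_n}$, where $R=\oplus_{i\ge0}R^i$ is a braided Hopf algebra. The lifting method \cite{AS} divides the classification into three problems.
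\begin{enumerate}
\item[(a)] Find the Yetter--Drinfeld modules $V$ with $\dim\BV(V)<\infty$.
\item[(b)] Decide whether $R$ equals the Nichols algebra $\BV(R^1)$.
\item[(c)] For each $V$ in (a), find all $A$ with $\gr A\simeq\BV(V)\#\ku^{\Sn_n}$.
\end{enumerate}
The following is known.
\begin{itemize}
\item The classification was carried out by Andruskiewitsch and Vay for $n=3$ \cite{AV}, and by Garc\'ia Iglesias and Vay for $n=4$ \cite{GV}.
\item For $n\geq6$, Andruskiewitsch, Angiono, Heckenberger, Lentner, Reiher and Vendramin have recently shown that $V=0$ is the only solution of (a) \cite{A+}.
\item For $n=5$, two modules supported on the transpositions have Nichols algebras of dimension $8\,294\,400$, and (b) holds for them \cite{GG}. The only other simple candidate is supported on the class of $(12)(345)$ \cite{AFGV}.
\end{itemize}
As far as we know, both (a) and (c) were open for $n=5$. We solve them here.

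Let $\cO$ be the set of the ten transpositions of $\Sn_5$, and let $\mathfrak A$ be the quotient of $\ku^{\cO}$ by the constant functions. The group $\Gamma=\ku^\times\times\Sn_5$ acts on the $9$-dimensional space $\mathfrak A$ by
\begin{equation}\label{eq:action}
\bigl(a\triangleleft(\mu,\theta)\bigr)_t=\mu\,a_{\theta t\theta^{-1}},\qquad t\in\cO.
\end{equation}
Definition \ref{def:A} attaches a Hopf algebra $\cA^\eta_a$ to each sign $\eta$ and each $a\in\mathfrak A$. Our result, proved as Theorem \ref{thm:main}, reads as follows.

\begin{maintheorem}
Let $n\geq5$. Finite-dimensional non-semisimple Hopf algebras with coradical $\ku^{\Sn_n}$ exist only for $n=5$. In that case $(\eta,a)\mapsto\cA^\eta_a$ induces a bijection from $\{+,-\}\times\mathfrak A/\Gamma$ onto the set of their isomorphism classes. Each $\cA^\eta_a$ has dimension $995\,328\,000$ and is a cocycle deformation of $\gr\cA^\eta_a$.
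\end{maintheorem}

Together with \cite{AV,GV}, this settles the problem for every non-abelian symmetric group. The assertion for $n\ge6$ is an immediate consequence of \cite{A+}; our contribution is the case $n=5$, which rests on two results.

First, the Nichols algebra of the class of $(12)(345)$ is infinite-dimensional (Theorem \ref{thm:23}). We prove this with the semisimplification method introduced in \cite{A+}, applied in characteristic $2$.

Second, $\cA_a^\eta$ has the expected dimension for every $a$. In \cite{AV} the corresponding step uses the Diamond Lemma. We show instead that the group containing the obstructions to deformation is zero (Theorem \ref{thm:tor}). Work of Kapranov--Schechtman \cite{KS} and Chang \cite{Ch} relates this group to a compactified Hurwitz space, and we deduce its vanishing from a property of Springer fibres of type $E_8$. The smallness of Chang's compactification, which is conditional in degree $5$ in \cite{Ch}, is not needed.

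\section{Preliminaries}

\subsection{Notation}
Throughout, $G$ is a finite group with identity $e$, and $(\delta_g)_{g\in G}$ is the basis of primitive idempotents of $\ku^G$. The component of degree $g$ of a $G$-graded space $M$ is $M_g$. The coradical filtration of $A$ is $(A_i)_{i\geq0}$. We use Sweedler notation, and refer to \cite{AS,HS} for Nichols algebras.

\subsection{Yetter--Drinfeld modules over $\ku^G$}\label{ss:yd}
Such a module is a $G$-graded space $V$ with a right action of $G$ satisfying $V_g\cdot h=V_{h^{-1}gh}$. The element $\delta_g$ acts as the projection onto $V_g$, the coaction is $v\mapsto\sum_h\delta_h\ot v\cdot h$, and the braiding is $c(v\ot w)=w\ot v\cdot h$ for $w\in V_h$. In the Hopf algebra $T(V)\#\ku^G$ we have
\begin{equation}\label{eq:smash}
\delta_hv=v\delta_{g^{-1}h},\qquad \D(v)=v\ot1+\sum_{h\in G}\delta_h\ot v\cdot h,\qquad v\in V_g.
\end{equation}
The space $\cJ(V)=\ker(\id+c)\subset V\ot V$ of quadratic relations of $\BV(V)$ is a submodule consisting of primitive elements of $T(V)$. So the formula for $\D$ in \eqref{eq:smash} also holds for elements of $\cJ(V)$. We call $\BV(V)$ \emph{quadratic} if $\cJ(V)$ generates its defining ideal.

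A Yetter--Drinfeld module $M$ over $\ku G$ gives one over $\ku^G$, denoted $M^\dagger$, by $M^\dagger_g=M_{g^{-1}}$ and $v\cdot h=h^{-1}\cdot v$. Every module over $\ku^G$ arises in this way. The two braidings are conjugate under the flip, so $\BV(M^\dagger)\simeq\BV(M)^{\rm op}$, and the components of degree $e$ correspond.

\subsection{The Nichols algebras of the transpositions}\label{ss:transp}
For $\eta=\pm$, let $M^\eta$ be spanned by elements $x_{ij}=\eta x_{ji}$ of degree $(ij)\in\cO$. The action of $h\in\Sn_5$ is
\[
h\cdot x_{ij}=\sgn(h)\,x_{h(i)h(j)}\ \text{ on }M^+,\qquad h\cdot x_{ij}=x_{h(i)h(j)}\ \text{ on }M^-.
\]
These are simple, self-dual, non-isomorphic Yetter--Drinfeld modules over $\ku\Sn_5$. Put $V^\eta=(M^\eta)^\dagger$. The space $\cJ(V^\eta)$ is spanned by the squares $x_t^2:=x_{ij}^2$, $t=(ij)$, together with
\begin{equation}\label{eq:rels}
x_{ij}x_{kl}+\eta\,x_{kl}x_{ij},\qquad x_{ij}x_{jk}+x_{jk}x_{ki}+x_{ki}x_{ij}\qquad(i,j,k,l\text{ distinct}).
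\end{equation}
Each of these elements is homogeneous, its degree $g$ is an even permutation, and it is fixed by $g$. The squares span $\cJ(V^\eta)_e$.

By a computation of Gra\~na, both algebras $\BV(M^\eta)$ are quadratic of dimension $8\,294\,400$; see \cite{GG}. The same therefore holds for $\BV(V^\eta)$.

\subsection{The first term of the coradical filtration}\label{ss:A1}
Let $H=\ku^G$ and let $A$ be a Hopf algebra with $\gr A\simeq\BV(V)\#H$. By \cite[Prop.~2.4]{AV}, there is a surjective Hopf algebra map $\phi:T(V)\#H\to A$ that is the identity on $H$ and maps $(\ku\oplus V)\#H$ bijectively onto $A_1$.

Given a Yetter--Drinfeld module $M$ over $H$ and $\lambda\in M_e^*$, extend $\lambda$ by zero on the other components and set
\[
f_\lambda(m)=\sum_{h\in G}\bigl(\lambda(m)-\lambda(m\cdot h)\bigr)\delta_h\in H,\qquad m\in M.
\]

\begin{lemma}\label{le:skew}
Let $\psi:M\to A$ be $H$-linear for the adjoint action on $A$, and assume that $\D\psi(m)=\psi(m)\ot1+\sum_h\delta_h\ot\psi(m\cdot h)$ for all $m\in M$. Then $\psi=\phi\circ u+f_\lambda$ for some morphism of Yetter--Drinfeld modules $u:M\to V$ and some $\lambda\in M_e^*$.
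\end{lemma}

\begin{proof}
The image of $\psi$ lies in $A_1$, which we identify with $H\oplus(V\#H)$ through $\phi$. Write $\psi=\psi_0+\psi_1$ accordingly; both summands satisfy the hypotheses. The component of the equation for $\psi_1$ in $(V\#H)\ot H$ says that $\psi_1(M)\subset V$. The component in $H\ot(V\#H)$ says that $\psi_1$ is colinear. Take $u=\psi_1$.

The adjoint action of $H$ on itself is trivial, so $\psi_0$ vanishes on $M_g$ for $g\ne e$. Its equation reads $\psi_0(m)(hk)=\psi_0(m)(h)+\psi_0(m\cdot h)(k)$. Averaging over $k$ gives $\psi_0=f_\lambda$ with $\lambda(m)=|G|^{-1}\sum_k\psi_0(m)(k)$.
\end{proof}

\section{Nichols algebras over $\Sn_5$}

\subsection{The class of type $(2,3)$}
Let $X$ be the conjugacy class of $\pi=(12)(345)$ in $\Sn_5$. Let $M_{2,3}$ be the Yetter--Drinfeld module over $\ku\Sn_5$ with basis $(v_g)_{g\in X}$, where $v_g$ has degree $g$ and $h\cdot v_g=\sgn(h)v_{hgh^{-1}}$. Fix an algebraic closure $\FF$ of $\FF_2$ and an element $\omega\in\FF^\times$ of order $3$.

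\begin{lemma}\label{le:square}
Let $D$ be a braided vector space of diagonal type over $\FF$ with matrix $(q_{ij})_{i,j\in\mathbb Z/4}$. Put $\ell_i=q_{i,i+1}q_{i+1,i}$ and assume that, for all $i$,
\begin{equation}\label{eq:square}
\ell_i\in\{\omega,\omega^2\},\qquad q_{ii}=\ell_{i-1}\ell_i,\qquad q_{i,i+2}q_{i+2,i}=1.
\end{equation}
Then $\dim\BV(D)=\infty$.
\end{lemma}

\begin{proof}
Over any field, a finite-dimensional Nichols algebra of diagonal type admits all reflections and has finitely many real roots \cite[Chapters 14, 15]{HS}. Its Cartan matrix is given, for $i\neq j$, by
\[
-c_{ij}=\min\{m\ge0:(1+q_{ii}+\dots+q_{ii}^m)(1-q_{ii}^mq_{ij}q_{ji})=0\}.
\]
If $\ell_{i-1}\neq\ell_i$, then $q_{ii}=1$ and $1+q_{ii}=0$. Otherwise $q_{ii}\ell_{i-1}=q_{ii}\ell_i=1$. In both cases $c_{i,i\pm1}=-1$ and $c_{i,i+2}=0$, so the Cartan matrix is of affine type $A_3^{(1)}$.

The $i$-th reflection replaces $\alpha_i$ by $-\alpha_i$ and $\alpha_{i\pm1}$ by $\alpha_{i\pm1}+\alpha_i$, and fixes $\alpha_{i+2}$. Denote the reflected data by primes. Using $q_{ii}^3=1$ we find
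\begin{gather*}
\ell_i'=\ell_i^{-1}q_{ii}^{-2}=\ell_{i-1},\qquad \ell'_{i+1}=\ell_{i+1},\qquad q'_{i-1,i+1}q'_{i+1,i-1}=\ell_{i-1}\ell_iq_{ii}^2=1,\\
q'_{i+1,i+1}=q_{i+1,i+1}\,\ell_i\,q_{ii}=\ell_{i-1}\ell_{i+1}=\ell'_i\ell'_{i+1}.
\end{gather*}
The formulas on the side of $i-1$ are symmetric, while $q_{ii}$, $q_{i+2,i+2}$ and $q_{i,i+2}q_{i+2,i}$ do not change. Thus reflections preserve \eqref{eq:square}, and all iterated reflections of $D$ have the same Cartan matrix. The real roots are then those of $A_3^{(1)}$, and there are infinitely many.
\end{proof}

\begin{theorem}\label{thm:23}
The Nichols algebra $\BV(M_{2,3})$ is infinite-dimensional.
\end{theorem}

\begin{proof}
Suppose that it is finite-dimensional. As in \cite{HMV}, we pass to positive characteristic. Let $B$ be the Nichols algebra of the module over $\FF\Sn_5$ defined by the same formulas. The quantum symmetrizers are integer matrices in the monomial bases, and their ranks cannot increase modulo $2$. Hence $\dim B<\infty$.

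Next we apply the functor of \cite[\S2]{A+}, which is elementary in characteristic $2$. Let $\tau=(12)$ and let $C$ be its centralizer; note that $\pi\in C$. For a finite-dimensional $\FF\langle\tau\rangle$-module $M$ put
\[
\overline M=M^\tau/(1+\tau)M.
\]
Since $M$ is the direct sum of a trivial and a free module, the natural map $\overline M\ot\overline{M'}\to\overline{M\ot M'}$ is bijective. If $M$ is a Yetter--Drinfeld module over $\FF\Sn_5$, then $\oplus_{g\notin C}M_g$ is free over $\FF\langle\tau\rangle$. So $\overline M=\oplus_{g\in C}\overline{M_g}$ is a Yetter--Drinfeld module over $\FF C$, and its braiding is induced by that of $M$. Consequently $\overline B$ is a finite-dimensional Hopf algebra in Yetter--Drinfeld modules over $\FF C$.

We exhibit four primitive elements of $\overline B$. The classes $u_1$ of $v_\pi$ and $u_3$ of $v_{\pi^{-1}}$ are nonzero, primitive and fixed by $\pi$. For $\{i,j,k\}=\{3,4,5\}$ let $g_k=(ij)(12k)\in X$. Then
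\[
\tau g_k\tau=g_k^{-1},\qquad \pi g_k\pi^{-1}=g_{\pi(k)}^{-1}.
\]
The braiding interchanges $v_g\ot v_{g^{-1}}$ and $v_{g^{-1}}\ot v_g$. Therefore $B^2_e$ has a basis formed by the elements $v_gv_{g^{-1}}=v_{g^{-1}}v_g$, one for each pair $\{g,g^{-1}\}\subset X$, and $\Sn_5$ permutes this basis. The basis elements $y_k=v_{g_k}v_{g_k^{-1}}$ are fixed by $\tau$, so their classes in $\overline B$ are linearly independent. These classes are primitive, because
\[
\D(y_k)=y_k\ot1+1\ot y_k+(1+\tau)\bigl(v_{g_k}\ot v_{g_k^{-1}}\bigr).
\]
Since $\pi\cdot y_k=y_{\pi(k)}$, their span contains eigenvectors $u_2$ and $u_4$ of $\pi$ with eigenvalues $\omega$ and $\omega^2$.

The elements $u_1,u_2,u_3,u_4$ have degrees $\pi,e,\pi^{-1},e$, and $\pi$ acts on them by $1,\omega,1,\omega^2$. They span a braided subspace $D$ of diagonal type with
\[
q_{ii}=1,\qquad q_{i,i+2}q_{i+2,i}=1,\qquad(\ell_1,\ell_2,\ell_3,\ell_4)=(\omega,\omega^2,\omega,\omega^2).
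\]
Filter the subalgebra of $\overline B$ generated by $D$ by word length. The associated graded algebra is a graded braided Hopf algebra generated by $D$ in degree one, so it maps onto $\BV(D)$. Hence $\dim\BV(D)<\infty$, contradicting Lemma \ref{le:square}.
\end{proof}

\begin{cor}\label{cor:nichols}
Let $n\ge5$ and let $M\neq0$ be a Yetter--Drinfeld module over $\ku\Sn_n$. Then $\dim\BV(M)<\infty$ if and only if $n=5$ and $M\simeq M^+$ or $M\simeq M^-$.
\end{cor}

\begin{proof}
For $n\geq6$ this is \cite[Cor.~1.2]{A+}; the base field plays no role, as all modules are defined over $\overline{\mathbb Q}$. Let $n=5$ and $\dim\BV(M)<\infty$. By \cite[Thm.~1.1]{AFGV}, each simple summand of $M$ is $M^+$, $M^-$ or $M_{2,3}$. Theorem \ref{thm:23} excludes the last one. If there were two summands, then $\oplus_{g\in\Sn_3}M_g$ would be a non-simple Yetter--Drinfeld module over $\ku\Sn_3$ with finite-dimensional Nichols algebra. There is no such module \cite[Thm.~4.5]{AHS}. The converse was recalled in \S\ref{ss:transp}.
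\end{proof}

\subsection{Homology in degree $e$}
The groups $\Tor^{\BV(V)}_i(\ku,\ku)$ inherit the $G$-grading and the $\mathbb N_0$-grading of $\BV(V)$. We now prove that their components of degree $e$ vanish for $V=V^\pm$ and odd $i$. The algebras are defined over $\mathbb Q$, so we may take $\ku=\CC$. Cohomology is taken with complex coefficients. We need three known results.

\smallskip
\noindent\textbf{(I)} (Kapranov--Schechtman \cite[Cor.~3.3.5]{KS}, applied in the category of Yetter--Drinfeld modules over $\CC G$.) Let the $k$-th generator of the braid group act on $M^{\ot N}$ by $-c_k$, where $c_k$ is the braiding of the factors $k$ and $k+1$. This defines a $G$-graded local system $\cL_N$ on the open subset of reduced divisors in $\Sym^N\CC$. Let $\IC(\cL_N)$ be its intermediate extension, placed so that $\cL_N$ lies in degree $0$. Then the part of internal degree $N$ of $\Tor_i^{\BV(M)}(\CC,\CC)$ is isomorphic to $H^{N-i}(\Sym^N\CC,\IC(\cL_N))$ as a $G$-graded space.

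\smallskip
\noindent\textbf{(II)} (Chang \cite[\S1.1.1]{Ch}.) There is a connected reductive group $\bG$ acting on $W=\CC^4\ot\Lambda^2\CC^5$, with the same image in $\GL(W)$ as $\GL_4\times\GL_5$, that has the following properties. It has an open orbit $\bG w_0=\{\disc\neq0\}$, where $\disc$ is a relative invariant, and the stabilizer of $w_0$ is $\Sn_5$. Let $\mathcal R_N$ be the stack of pairs $(E,s)$, where $E$ is a $\bG$-torsor on $\PP^1$ and $s$ is a section of $E\times^{\bG}W$ such that the zero scheme $\br(s)$ of $\disc(s)$ is a divisor of degree $N$. Away from $\br(s)$, the points $p\in E$ with $s=[p,w_0]$ form an $\Sn_5$-torsor $E_s$, that is, a covering of degree $5$. Then $\mathcal R_N$ is a smooth Deligne--Mumford stack and $\br:\mathcal R_N\to\Sym^N\PP^1$ is proper. Over the reduced divisors, $\mathcal R_N$ is the Hurwitz stack of simply branched, possibly disconnected, covers of degree $5$.

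\smallskip
\noindent\textbf{(III)} (De Concini--Lusztig--Procesi \cite{DLP}.) The variety of Borel subalgebras containing a given nilpotent element of a complex semisimple Lie algebra has no cohomology in odd degrees.

\smallskip
Let $\nu$ be a cocharacter of $\bG$, with weight spaces $W_i\subset W$. Put $U_\nu=\oplus_{i\le0}W_i$. Let $P_\nu\subset\bG$ be the parabolic subgroup whose Lie algebra is the sum of the non-positive weight spaces of $\nu$; it stabilizes $U_\nu$. Define
\[
Y_\nu=\{gP_\nu\in\bG/P_\nu:\ g^{-1}w_0\in U_\nu\}.
\]
Varieties of this kind were introduced in \cite{DLP}.

\begin{lemma}\label{le:hess}
The odd cohomology of $Y_\nu$ is zero.
\end{lemma}

\begin{proof}
Grade the simple Lie algebra $\mathfrak e=\oplus_j\mathfrak e_j$ of type $E_8$ by the coefficient of the simple root $\alpha_5$, in Bourbaki's numbering. Let $\gamma$ be the corresponding cocharacter. Its centralizer $L$ is a Levi subgroup of type $A_3+A_4$. We can identify $\mathfrak e_1$ with $W$ so that $L$ and $\bG$ have the same image in $\GL(W)$. The kernels of both actions are central, and $Y_\nu$ does not change when $\nu$ is replaced by a positive multiple. We may therefore replace $\bG$ by $L$, and view $\nu$ as a cocharacter of a maximal torus of $L$.

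The element $w_0\in\mathfrak e_1$ is nilpotent and is rescaled by $\gamma$. So $\gamma$ acts on the variety $\mathcal B$ of Borel subalgebras containing $w_0$. By (III) and the localization theorem for circle actions, the fixed locus $\mathcal B^\gamma$ has no odd cohomology.

Choose a regular cocharacter $\gamma'$ of the torus. Call a root $\alpha$ positive if $(-\langle\alpha,\nu\rangle,\langle\alpha,\gamma\rangle,\langle\alpha,\gamma'\rangle)$ is lexicographically positive. The resulting Borel subalgebra $\mathfrak b$ satisfies $\mathfrak b\cap\mathfrak e_1=U_\nu$, and its stabilizer $B_L$ in $L$ is a Borel subgroup of $L$ contained in $P_\nu$. The orbit $L\cdot\mathfrak b\simeq L/B_L$ is a connected component of the $\gamma$-fixed locus in the flag variety of $\mathfrak e$. Hence
\[
Y'=\mathcal B\cap L\cdot\mathfrak b\simeq\{gB_L:\ g^{-1}w_0\in U_\nu\}
\]
is open and closed in $\mathcal B^\gamma$, and so has no odd cohomology. Finally, $Y'\to Y_\nu$ is a restriction of the flag bundle $L/B_L\to L/P_\nu$. By the Leray--Hirsch theorem, $H^*(Y_\nu)$ embeds in $H^*(Y')$.
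\end{proof}

Let $\cQ_N$ be the stack of triples $(E,s,p)$, where $(E,s)\in\mathcal R_N$, $\infty\notin\br(s)$, and $p$ is a point of $E_s$ over $\infty$. It is an $\Sn_5$-torsor over $\br^{-1}(\Sym^N\CC)$, so it is smooth, and $\br:\cQ_N\to\Sym^N\CC$ is proper. An automorphism of a triple restricts to an automorphism of $E_s$ that fixes $p$, and is therefore trivial. Thus $\cQ_N$ is an algebraic space. Let $F_N$ be its fibre over the divisor $N\cdot0$.

The next proof follows the method used for affine Springer fibres by Goresky, Kottwitz and MacPherson \cite{GKM}.

\begin{lemma}\label{le:fibre}
The odd cohomology of $F_N$ is zero.
\end{lemma}

\begin{proof}
For $(E,s,p)\in F_N$, the torsor $E_s$ is defined on the affine line $\PP^1\setminus\{0\}$. It therefore has a unique section through $p$, and the same holds in families. This section trivializes $E$ away from $0$, and $s$ becomes the constant $w_0$. Conversely, a $\bG$-torsor trivialized away from $0$ gives a point of $F_N$ if $w_0$ extends across $0$ with discriminant of order $N$.

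Put $K=\bG(\CC[[z]])$. We have identified the compact space $F_N$ with the subvariety
\[
\{gK:\ g^{-1}w_0\in W[[z]],\ \operatorname{ord}_z\disc(g^{-1}w_0)=N\}
\]
of the affine Grassmannian $\bG(\CC((z)))/K$. It meets finitely many of the orbits $Kz^\nu K/K$. By the long exact sequence for cohomology with compact supports, it suffices to show that $H_c^{\rm odd}(Z)=0$ for each nonempty intersection $Z=F_N\cap Kz^\nu K/K$.

The order of $\disc(g^{-1}w_0)$ is constant on the orbit. Hence
\[
Z=\{kz^\nu K:\ k\in K,\ k^{-1}w_0\in\Lambda\},
\]
where
\[
\Lambda=W[[z]]\cap z^\nu W[[z]]=\bigoplus_iz^{\max(i,0)}W_i[[z]].
\]
For large $m$, the orbit is a homogeneous space of $K_m=\bG(\CC[z]/z^m)$, and $\Lambda\supset z^mW[[z]]$. The map $\bG\to W$, $g\mapsto g^{-1}w_0$, is \'etale, and so is the induced map of jet spaces $K_m\to W[[z]]/z^mW[[z]]$. The preimage of $Z$ in $K_m$ is the preimage of a linear subspace under this map. Therefore $Z$ is smooth.

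The loop rotations $k(z)z^\nu K\mapsto k(rz)z^\nu K$, $0\le r\le1$, retract the orbit onto $\bG z^\nu K/K\simeq\bG/P_\nu$. They preserve $Z$, because $\Lambda$ is stable under $z\mapsto rz$. Since $\Lambda\cap W=U_\nu$, they retract $Z$ onto $Y_\nu$. Lemma \ref{le:hess} now gives $H^{\rm odd}(Z)=0$, and Poincar\'e duality gives $H_c^{\rm odd}(Z)=0$.
\end{proof}

\begin{theorem}\label{thm:tor}
For $\eta=\pm$ and every odd $i$, we have $\Tor_i^{\BV(V^\eta)}(\ku,\ku)_e=0$.
\end{theorem}

\begin{proof}
By \S\ref{ss:yd} we may replace $V^\eta$ by $M^\eta$. Vendramin \cite{V} proved that the braidings of $M^+$ and $M^-$ differ by the twist with a $2$-cocycle of $\Sn_5$. Rescaling monomials therefore gives an isomorphism between the braid group representations $(M^+)^{\ot N}$ and $(M^-)^{\ot N}$ that preserves the $\Sn_5$-degree. By (I), it is enough to treat $M^+$.

For $M^+$, the component $\cL$ of degree $e$ of $\cL_N$ is the permutation local system of the Hurwitz action on
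\[
\{(t_1,\dots,t_N)\in\cO^N:\ t_1\cdots t_N=e\}.
\]
This set is empty for odd $N$, so assume that $N$ is even. These tuples classify the simply branched covers of degree $5$ with a given reduced branch divisor in $\CC$, unramified over $\infty$, and with a numbering of the fibre over $\infty$. By (II), $\cL$ is the restriction of $R\br_*\CC_{\cQ_N}$ to the reduced divisors.

As $\cQ_N$ is smooth and $\br$ is proper, the decomposition theorem \cite{BBD} shows that $\IC(\cL)$ is a direct summand of $R\br_*\CC_{\cQ_N}$. The complex $\IC(\cL)$ is constructible for the stratification by multiplicities, and this stratification is invariant under the scaling action that contracts $\Sym^N\CC$ to $N\cdot0$. Hence $H^j(\Sym^N\CC,\IC(\cL))$ is the $j$-th cohomology of the stalk at $N\cdot0$. By proper base change, it is a direct summand of $H^j(F_N)$. For odd $i$ the number $j=N-i$ is odd, and we conclude by Lemma \ref{le:fibre} and (I).
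\end{proof}

\section{Hopf algebras with coradical $\ku^{\Sn_n}$}

\subsection{Liftings over an arbitrary dual group algebra}
Let $V$ be a Yetter--Drinfeld module over $H=\ku^G$. For $\lambda\in\cJ(V)_e^*$ set
\[
\cA(V,\lambda)=\bigl(T(V)\#H\bigr)\big/\bigl\langle r-f_\lambda(r):\ r\in\cJ(V)\bigr\rangle.
\]
The use of cocycles to construct liftings is taken from \cite{GM,AAGMV}. The inductive argument below is Gerstenhaber's obstruction calculus \cite{Ge}.

\begin{prop}\label{prop:lift}
Assume that $B=\BV(V)$ is finite-dimensional and quadratic, and that $\Tor_3^B(\ku,\ku)_e=0$. Then, for every $\lambda$, the algebra $\cA(V,\lambda)$ is a quotient Hopf algebra of $T(V)\#H$ and a cocycle deformation of $\cH=B\#H$. In particular, its coradical is $H$ and $\gr\cA(V,\lambda)\simeq\cH$.
\end{prop}

\begin{proof}
Since $H$ is semisimple, $H^3(\cH,\ku)=\Ext^3_B(\ku,\ku)^H$. This is the dual of $\Tor_3^B(\ku,\ku)_e$, so it is zero. We compute it with the normalized Hochschild complex, which is graded; let $\partial$ be its differential.

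We look for a Hopf $2$-cocycle $\sigma=\sum_{j\geq0}\sigma_j$ on $\cH$, where $\sigma_j:\cH\ot\cH\to\ku$ vanishes outside total degree $j$, $\sigma_0=\e\ot\e$, and $\sigma_j$ is a normalized cochain for $j>0$. The part of degree $j$ of the cocycle identity is $\partial\sigma_j=o_j$, where
\begin{align*}
o_j(x,y,z)=\sum_{0<i<j}\Bigl(&\sigma_i(x_{(1)},y_{(1)})\,\sigma_{j-i}(x_{(2)}y_{(2)},z)\\
&-\sigma_i(y_{(1)},z_{(1)})\,\sigma_{j-i}(x,y_{(2)}z_{(2)})\Bigr).
\end{align*}

Take $\sigma_1=0$, so that $o_2=0$. Extend $\lambda$ to a linear form $\tilde\lambda$ on $V\ot V$ that vanishes in all $G$-degrees other than $e$. Put
\[
\sigma_2(vf,wf')=\tilde\lambda(v\ot f\cdot w)\,\e(f'),\qquad v,w\in V,\ f,f'\in H,
\]
and let $\sigma_2$ vanish in all other bidegrees. For $x,y\in V\#H$ and $f\in H$ we have
\[
\sigma_2(fx,y)=\e(f)\sigma_2(x,y)=\sigma_2(x,yf),\qquad\sigma_2(xf,y)=\sigma_2(x,fy).
\]
These identities say that $\partial\sigma_2=0$.

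Let $j\ge3$ and suppose that the equations of degree $<j$ have been solved. Then $\sum_{i<j}\hbar^i\sigma_i(x_{(1)},y_{(1)})x_{(2)}y_{(2)}$ is an associative product on $\cH[\hbar]/(\hbar^j)$. The obstruction to extending it modulo $\hbar^{j+1}$ is a Hochschild $3$-cocycle with values in $\cH$ \cite{Ge}, and its composite with $\e$ is $o_j$. So $o_j$ is a normalized $3$-cocycle of degree $j$, and it equals $\partial\sigma_j$ for a suitable $\sigma_j$. The process terminates because $\cH$ is finite-dimensional. The resulting $\sigma$ is convolution invertible, since $\sigma-\sigma_0$ is nilpotent.

Let $\cH^\sigma$ be the coalgebra $\cH$ with the product
\[
x*y=\sigma(x_{(1)},y_{(1)})\,x_{(2)}y_{(2)}\,\sigma^{-1}(x_{(3)},y_{(3)}).
\]
It is a filtered Hopf algebra with associated graded algebra $\cH$, so it is generated by $H$ and $V$. As $\sigma_1=0$, the products $*$ and $\cdot$ agree in total degree at most $1$. We obtain a surjective Hopf algebra map $T(V)\#H\to\cH^\sigma$. For $v,w\in V$, \eqref{eq:smash} gives
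\[
v*w=vw+\tilde\lambda(v\ot w)1-\sum_{h\in G}\tilde\lambda\bigl((v\ot w)\cdot h\bigr)\delta_h.
\]
Hence each $r\in\cJ(V)$ is sent to $f_\lambda(r)$, and $\cA(V,\lambda)$ maps onto $\cH^\sigma$. On the other hand, $\dim\cA(V,\lambda)\le\dim\cH$ because $B$ is quadratic. Thus $\cA(V,\lambda)\simeq\cH^\sigma$.
\end{proof}

\subsection{The classification}

\begin{definition}\label{def:A}
For $\eta=\pm$ and $a\in\ku^\cO$, let $\cA^\eta_a$ be the quotient of $T(V^\eta)\#\ku^{\Sn_5}$ by the ideal generated by the elements \eqref{eq:rels} and
\begin{equation}\label{eq:squares}
x_t^2-\sum_{h\in\Sn_5}\bigl(a_t-a_{h^{-1}th}\bigr)\delta_h,\qquad t\in\cO.
\end{equation}
\end{definition}

This algebra depends only on the class of $a$ in $\mathfrak A$. Since $x_t^2\cdot h=x_{h^{-1}th}^2$, it equals $\cA(V^\eta,\lambda)$ for the form $\lambda(x_t^2)=a_t$.

\begin{theorem}\label{thm:main}
\begin{enumerate}
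\item[(a)] Let $n\geq5$ and let $A$ be a finite-dimensional non-semisimple Hopf algebra with coradical $\ku^{\Sn_n}$. Then $n=5$ and $A\simeq\cA^\eta_a$ for some $\eta$ and $a$.
\item[(b)] Every $\cA_a^\eta$ is a cocycle deformation of $\BV(V^\eta)\#\ku^{\Sn_5}$. It is a non-semisimple Hopf algebra of dimension $995\,328\,000$ with coradical $\ku^{\Sn_5}$.
\item[(c)] $\cA^\eta_a\simeq\cA^{\eta'}_b$ if and only if $\eta=\eta'$ and the classes of $a$ and $b$ in $\mathfrak A$ lie in the same $\Gamma$-orbit.
\end{enumerate}
\end{theorem}

\begin{proof}
We begin with (b). By \S\ref{ss:transp} and Theorem \ref{thm:tor}, Proposition \ref{prop:lift} applies to $V^\eta$. The dimension is $120\cdot8\,294\,400$. The Hopf algebra is not cosemisimple, so it is not semisimple by the Larson--Radford theorem.

\smallskip
(a) Write $\gr A\simeq R\#\ku^{\Sn_n}$ and $V=R^1$. Then $V\neq0$ and $\BV(V)\subset R$. By Corollary \ref{cor:nichols}, $n=5$ and $V\simeq V^\eta$ for some $\eta$.

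We recall the standard argument showing that $R=\BV(V)$; see \cite{AG,GG}. The graded dual $R^*$ is generated by its component $V^*\simeq V$ of degree one \cite[\S2.1]{AS}. Let $r\in R^*$ be the image of one of the spanning elements of $\cJ(V)$ listed in \S\ref{ss:transp}. Then $r$ is primitive and is fixed by its own degree, so $c(r\ot r)=r\ot r$. In characteristic $0$, a nonzero element with these properties generates a polynomial algebra. Hence $r=0$. As $\BV(V)$ is quadratic, it maps onto $R^*$. Thus $\dim R\le\dim\BV(V)$, and $R=\BV(V)$.

Let $\phi$ be as in \S\ref{ss:A1}, and apply Lemma \ref{le:skew} to its restriction to $\cJ(V)$. The morphism $u:\cJ(V)\to V$ is zero, since $\cJ(V)$ is supported on even permutations and $V$ on odd ones. So $\phi(r)=f_\lambda(r)$ for all $r\in\cJ(V)$ and some $\lambda$. Therefore $\phi$ induces a surjection $\cA_a^\eta\to A$, where $a_t=\lambda(x_t^2)$. By (b) the two dimensions agree, so this map is an isomorphism.

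\smallskip
(c) For $(\mu,\theta)\in\Gamma$, the assignments $\delta_g\mapsto\delta_{\theta^{-1}g\theta}$ and $v\mapsto\mu\,v\cdot\theta$ define a Hopf algebra automorphism of $T(V^\eta)\#\ku^{\Sn_5}$. It preserves the span of \eqref{eq:rels}. It sends the elements \eqref{eq:squares} for $a$ to nonzero multiples of those for $a\triangleleft(\mu^{-2},\theta)$. So it induces an isomorphism
\begin{equation}\label{eq:iso}
\cA^\eta_a\simeq\cA^\eta_{a\triangleleft(\mu^{-2},\theta)}.
\end{equation}
Every element of $\ku^\times$ is a square, so the condition in (c) is sufficient.

Conversely, let $\Theta:\cA^\eta_a\to\cA^{\eta'}_b$ be an isomorphism. Its restriction to the coradicals comes from an automorphism of $\Sn_5$, which is inner. After composing with one of the maps \eqref{eq:iso}, we may assume that $\Theta$ is the identity on $\ku^{\Sn_5}$.

Apply Lemma \ref{le:skew} to $\Theta|_{V^\eta}$, taking for $\phi$ the canonical projection onto $\cA_b^{\eta'}$. Since $V^\eta_e=0$, the map $\Theta|_{V^\eta}$ is a nonzero morphism of Yetter--Drinfeld modules $V^\eta\to V^{\eta'}$. By Schur's lemma, $\eta=\eta'$ and $\Theta|_{V^\eta}=\mu\id$ for some $\mu\in\ku^\times$. Applying $\Theta$ to \eqref{eq:squares} gives
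\[
a_t-a_{h^{-1}th}=\mu^2\bigl(b_t-b_{h^{-1}th}\bigr),\qquad t\in\cO,\ h\in\Sn_5.
\]
Hence $a-\mu^2b$ is a constant function, as required.
\end{proof}

\begin{obs}
Garc\'ia and Garc\'ia Iglesias \cite{GG} described the finite-dimensional pointed Hopf algebras over $\Sn_5$ whose infinitesimal braiding is $M^+$ or $M^-$. By Corollary \ref{cor:nichols}, their description covers every finite-dimensional pointed Hopf algebra over $\Sn_5$ other than the group algebra.
\end{obs}

\end{document}
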